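\documentclass[a4paper,oneside]{article}
\usepackage[top=4cm,bottom=3.5cm,left=3.5cm,right=3.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[UKenglish]{babel}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\FS}{FS}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defin}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newtheorem{problem}[thm]{Problem}
\newtheorem{question}[thm]{Question}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{alphco}[alphthm]{Corollary}

\title{Monochromatic Diophantine definitions in $\mathbb N$}
\author{Claude}
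\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every computably enumerable set has a Diophantine definition whose witnesses can be found inside one colour of any finite colouring of $\N$. It follows that partition regularity of polynomial equations over $\N$ is $\Pi^0_2$-complete, already for a single family of quartic equations in a fixed number of variables. Thus Rado's Theorem has no effective analogue for polynomial equations. We also construct an equation whose failure to be partition regular is not detected by any computable colouring, and a translation-invariant equation which is partition regular but not density regular.
\end{abstract}

\section*{Introduction}

\paragraph{Equations and colours.}
A system of Diophantine equations is \emph{$r$-regular} if every colouring of $\N=\{1,2,\ldots\}$ with $r$ colours admits a solution whose coordinates all have the same colour. It is \emph{partition regular} if it is $r$-regular for all $r$. In 1933, Rado~\cite{rado} determined the partition regular linear systems. His criterion is a finite test on the coefficients, and a system that fails the test is defeated by an explicit colouring. For homogeneous systems, one colours each number by its last nonzero digit in a large prime base.

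Much of arithmetic Ramsey theory has been driven by the search for a corresponding theorem about polynomial equations. Progress has come from three directions.
\begin{itemize}
\item Various nonlinear equations and patterns are known to be partition regular. Examples are $x^2-y^2=z$~\cite{moreira}, diagonal equations in sufficiently many variables that satisfy Rado's condition~\cite{clp}, and the pattern $x,y,x+y,y/x$~\cite{dlmrv}. Hindman's conjecture on finite sums and products is proved in the recent preprint~\cite{openai}.
\item General necessary conditions appear in~\cite{dl,blm}. Di Nasso, Luperi Baglini, Mennuni, Ragosta and Vegnuti~\cite{dlmrv} use $p$-adic and Archimedean obstructions to study products of shifts, and reduce the equations $z=q(ax+n)(by+m)$ to a few remaining families.
\item Farhangi, Jackson and Mance~\cite{fjm} study the problem from the point of view of computability. Over rings such as $\mathbb F_q[t]$ they prove that partition regularity is $\Pi^0_2$-complete. Over the integers they prove that it is undecidable, even for homogeneous equations, under the hypothesis that Hilbert's Tenth Problem over $\Q$ is unsolvable.
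\end{itemize}

The last of these is the closest to the present paper, and there is a simple reason why it involves $\Q$. By van der Waerden's Theorem, in any finite colouring every rational number is a quotient of two differences of elements of one colour. So rational unknowns can be added to a partition problem at no cost. Integer unknowns are another matter, since the variables used to express that a quotient is an integer must themselves be monochromatic.

\paragraph{Results.}
We show that integrality can be expressed with monochromatic variables. This gives the following Ramsey version of the theorem of Davis, Putnam, Robinson and Matiyasevich.

\begin{alphthm}[Theorem~\ref{thm:main}]\label{athm:mrdp}
For every computably enumerable $S\subseteq\N^k$ there is an integer polynomial $P(a_1,\ldots,a_k,y_1,\ldots,y_m)$ of degree four such that
\begin{enumerate}
\item $S=\{a\in\N^k\mid \exists y\in\N^m\ P(a,y)=0\}$, and
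\item every finite colouring of $\N$ has a colour $C$ with
\[
S=\{a\in\N^k\mid \exists y\in C^m\ P(a,y)=0\}.
\]
\end{enumerate}
\end{alphthm}

The \emph{degree of regularity} of an equation is the supremum of those $r$ for which it is $r$-regular, and is $0$ if there are no solutions. It is infinite exactly when the equation is partition regular. Theorem~\ref{athm:mrdp} allows us to prescribe it by an arbitrary computer program. Let $W_e\subseteq\N$ be the set enumerated by the $e$-th Turing machine.

\begin{alphthm}\label{athm:degree}
There is an integer polynomial $P(e,x_1,\ldots,x_n)$ of degree four such that, for every $e\in\N$, the equation
\[
P(e,x_1,\ldots,x_n)=0
\]
in the variables $x_1,\ldots,x_n$ has degree of regularity exactly $|W_e|$.
\end{alphthm}

This determines the complexity of the polynomial version of Rado's problem.

\begin{alphco}\label{aco:complexity}\
\begin{enumerate}
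\item The set of polynomial equations that are partition regular over $\N$ is $\Pi^0_2$-complete. This remains true for quartic equations, and for systems of quadratic equations, in a fixed number of variables.
\item For each $r$, the set of $r$-regular polynomial equations is $\Sigma^0_1$-complete.
\item No algorithm assigns to each polynomial equation a number $r$ such that, if the equation is $r$-regular, then it is partition regular.
\end{enumerate}
\end{alphco}

For systems, decidability therefore ends with the degree treated by Rado. Moreover, neither the partition regular equations nor the remaining ones can be listed by an algorithm, so neither class is characterised by the existence of a finite, checkable certificate. This is more than undecidability, which would still allow every partition regular equation to have such a certificate. Nothing here depends on Hilbert's Tenth Problem over $\Q$. Theorem~\ref{athm:degree} and $\Pi^0_2$-completeness also hold over $\Z\setminus\{0\}$, and under the usual conventions that exclude trivial solutions (Remark~\ref{rem:conventions}).

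One could still hope to keep the other half of Rado's Theorem, namely a supply of explicit colourings that defeats every equation which is not partition regular. One could also hope for a general bound on the size of monochromatic solutions. Neither exists.

\begin{alphthm}\label{athm:computable}\
\begin{enumerate}
\item There is a quartic equation that is not $2$-regular, but has monochromatic solutions in every computable finite colouring of $\N$.
\item For every computable $g\colon\N\to\N$ there is a partition regular quartic equation with the following property. For each $r$ there is an $r$-colouring of $\N$ in which every monochromatic solution has a coordinate at least $g(r)$.
\end{enumerate}
\end{alphthm}

In particular, the equation in the first part passes every test by colourings computed from residues, valuations and digits.

Our last application concerns density. If a translation-invariant linear system has a solution with distinct coordinates, then by Szemer\'edi's Theorem it has one in every set of positive upper density. For translation-invariant polynomial equations, even partition regularity does not imply this.

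\begin{alphthm}\label{athm:density}
There is a translation-invariant quartic equation that has monochromatic solutions with distinct coordinates in every finite colouring of $\N$, but has no solution with distinct coordinates in some set of positive upper density.
\end{alphthm}

\paragraph{Methodology.}
By polynomial recurrence, if a curve is parametrised by integer polynomials with zero constant term, then it has a point, with nonzero parameter, whose coordinates are differences of elements of one colour. We therefore need a Diophantine definition of ``$t$ divides $z$'' whose witnesses lie on such a curve when $z=nt$, whatever the integer $n$. The obvious definition $z=tw$ does not qualify, as its witness is the constant $n$. In Section~\ref{sec:quotients} we obtain a suitable one from the equation $u^2-tuv+v^2=1$, viewed near the point $(t,u,v)=(0,0,1)$. Through this point passes one polynomial curve for each $n\in\Z$, and $n$ is its slope.

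This equation is a standard tool in the study of Hilbert's Tenth Problem~\cite[Chapter~2]{matiyasevich}, and the idea of reading off integers from the polynomial solutions of a Pell equation is due to Denef~\cite{denef}. The coding of rational unknowns by quotients of differences comes from~\cite{fjm}. What we add is a definition of divisibility that is valid for all integer solutions and has all its witnesses vanishing at the origin. After recalling some known theorems in Section~\ref{sec:tools}, we prove Theorem~\ref{athm:mrdp} in Section~\ref{sec:witnesses} and derive the other results in Sections~\ref{sec:degrees} and~\ref{sec:examples}.

\section{Integrality of quotients}\label{sec:quotients}

\begin{notation}\
\begin{enumerate}
\item We abbreviate ``partition regular'' to \emph{PR} and ``computably enumerable'' to \emph{c.e.}
\item A tuple is \emph{injective} if its coordinates are pairwise distinct.
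\item $T\Z[T]$ is the set of integer polynomials in $T$ with zero constant term.
\item $\FS(d_i\mid i\in\N)$ is the set of sums $\sum_{i\in F}d_i$ with $F\subseteq\N$ finite and nonempty.
\item The \emph{upper Banach density} of $A\subseteq\N$ is $d^*(A)=\limsup_{|I|\to\infty}|A\cap I|/|I|$, where $I$ ranges over finite intervals. The \emph{upper density} is obtained by using only initial intervals.
\item The $2$-adic valuation is denoted by $v_2$.
\end{enumerate}
\end{notation}

\begin{lemma}\label{lemma:descent}
If $t,u,v\in\Z$ satisfy $u^2-tuv+v^2=1$, then $t$ divides $uv$.
\end{lemma}
\begin{proof}
Fix $t$ and argue by induction on $|u|+|v|$. The claim is trivial if $uv=0$, so by symmetry assume $1\le|v|\le|u|$. The polynomial $X^2-tvX+v^2-1$ has the root $u$, and its other root is the integer $u'=tv-u$. From $uu'=v^2-1$ we get $|u'|<|u|$. By the inductive hypothesis, $t$ divides $u'v=tv^2-uv$. Hence it divides $uv$.
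\end{proof}

\begin{lemma}\label{lemma:curves}
For every $n\in\Z$ there are $U_n,V_n\in\Z[T]$ such that
\[
U_n^2-TU_nV_n+V_n^2=1,\qquad U_n\equiv nT,\quad V_n\equiv1\pmod{T^2}.
\]
\end{lemma}
\begin{proof}
Given $U,V\in\Z[T]$, put $V'=V-TU$ and $U'=U+TV'$. Expanding gives
\[
U'^2-TU'V'+V'^2=U^2+TUV'+V'^2=U^2-TUV+V^2.
\]
The map $(U,V)\mapsto(U',V')$ has matrix
\[
\sigma=\begin{pmatrix}1-T^2&T\\-T&1\end{pmatrix},
\]
of determinant $1$. So for every $n\in\Z$ the matrix $\sigma^n$ has entries in $\Z[T]$ and preserves the form $U^2-TUV+V^2$. Moreover
\[
\sigma^n\equiv\begin{pmatrix}1&nT\\-nT&1\end{pmatrix}\pmod{T^2}.
\]
Let $(U_n,V_n)$ be the image of $(0,1)$ under $\sigma^n$.
\end{proof}

\begin{pr}\label{pr:div}
Consider the system of quadratic equations
\begin{equation}\label{eq:div}
s=u(1+v),\qquad u^2+2v+v^2=ts,\qquad s-z=tw.
\end{equation}
\begin{enumerate}
\item In every integer solution, $t$ divides $z$.
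\item For every $n\in\Z$ there is a solution with $t=T$, $z=nT$ and $u,v,s,w\in T\Z[T]$.
\end{enumerate}
\end{pr}
\begin{proof}
The first two equations give $u^2-tu(1+v)+(1+v)^2=1$. By Lemma~\ref{lemma:descent}, in an integer solution $t$ divides $u(1+v)=s$, and hence also $z=s-tw$.

For the second point, take $u=U_n$, $v=V_n-1$ and $s=U_nV_n$. By Lemma~\ref{lemma:curves} these lie in $T\Z[T]$ and satisfy the first two equations. Since $s\equiv nT\pmod{T^2}$, the polynomial $w=(s-nT)/T$ lies in $T\Z[T]$ too.
\end{proof}

\begin{eg}
For $n=2$ we obtain
\[
u=2T-T^3,\qquad v=-T^2,\qquad s=2T-3T^3+T^5,\qquad w=-3T^2+T^4.
\]
\end{eg}

\section{Enumerable sets and large sets}\label{sec:tools}

We collect here the known results on which Theorem~\ref{athm:mrdp} rests. The first is the Davis--Putnam--Robinson--Matiyasevich Theorem, see~\cite{matiyasevich}.

\begin{fact}\label{fact:mrdp}
For every c.e.\ set $S\subseteq\N^k$ there are $\ell\ge k$ and polynomials $F_1,\ldots,F_h\in\Z[X_1,\ldots,X_\ell]$ of degree at most two such that $S$ is the projection of
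\[
\{n\in\Z^\ell\mid F_1(n)=\ldots=F_h(n)=0\}
\]
on the first $k$ coordinates.
\end{fact}

This form follows from the usual one in two steps. Lagrange's Four Squares Theorem expresses the sign conditions on all variables, and one then introduces a new unknown for each product of two factors that occurs in evaluating the polynomial.

The second is the IP polynomial Szemer\'edi Theorem of Bergelson and McCutcheon~\cite{bm}.

\begin{fact}\label{fact:bm}
Let $A\subseteq\N$ have $d^*(A)>0$, let $p_1,\ldots,p_q\in T\Z[T]$, and let $(d_i)_{i\in\N}$ be an increasing sequence in $\N$. There is $d\in\FS(d_i\mid i\in\N)$ such that, for infinitely many $x$,
\[
\{x,\ x+p_1(d),\ \ldots,\ x+p_q(d)\}\subseteq A.
\]
\end{fact}

\begin{defin}
In this paper, a set $C\subseteq\N$ is called \emph{large} if $d^*(C)>0$ and $C$ contains $\FS(d_i\mid i\in\N)$ for some increasing sequence $(d_i)_{i\in\N}$.
\end{defin}

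Supersets of large sets are large, and if $C$ is large then so is $nC$ for every $n\in\N$.

\begin{fact}\label{fact:large}
Every finite colouring of $\N$ has a large colour.
\end{fact}
\begin{proof}
Take the colour that belongs to a minimal idempotent of $(\beta\N,+)$. It is piecewise syndetic, so it has positive upper Banach density, and it contains the finite sums of an increasing sequence. See~\cite[Theorems~4.40 and~5.8]{hs}.
\end{proof}

\section{Witnesses in one colour}\label{sec:witnesses}

We first use Proposition~\ref{pr:div} to place the witnesses of an arbitrary Diophantine definition on polynomial curves through the origin.

\begin{pr}\label{pr:origin}
Let $S\subseteq\N^k$ be c.e. There are $M\in\N$ and finitely many polynomials $G_i\in\Z[a_1,\ldots,a_k,t,z_1,\ldots,z_M]$, of degree at most two, with the following properties.
\begin{enumerate}
\item If $(a,t,z)\in\Z^{k+1+M}$ is a common zero of the $G_i$ and $t\ne0$, then $a\in S$.
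\item For every $a\in S$ there is $Z\in(T\Z[T])^M$ such that $G_i(a,T,Z)=0$ in $\Z[T]$ for all $i$.
\end{enumerate}
\end{pr}
\begin{proof}
Take $F_1,\ldots,F_h$ and $\ell$ from Fact~\ref{fact:mrdp}. Let $M=5\ell$, and name the last $4\ell$ variables $u_j,v_j,s_j,w_j$, for $j\le\ell$. The equations $G_i=0$ are the following.
\begin{itemize}
\item[(a)] For each $j\le\ell$, the system~\eqref{eq:div} in the variables $t,z_j,u_j,v_j,s_j,w_j$.
\item[(b)] For each $j\le h$, the equation $t^2F_j(z_1/t,\ldots,z_\ell/t)=0$. Its left hand side is an integer quadratic form in $t,z_1,\ldots,z_\ell$.
\item[(c)] For each $j\le k$, the equation $z_j=a_jt$.
\end{itemize}

Consider an integer solution with $t\ne0$. By (a) and Proposition~\ref{pr:div}, the quotients $n_j=z_j/t$, for $j\le\ell$, are integers. By (b) they form a common zero of $F_1,\ldots,F_h$, and by (c) its first $k$ coordinates are $a_1,\ldots,a_k$. Thus $a\in S$.

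Conversely, let $a\in S$ and extend it to a common zero $n\in\Z^\ell$ of $F_1,\ldots,F_h$. Setting $t=T$ and $z_j=n_jT$ for $j\le\ell$ solves (b) and (c). Proposition~\ref{pr:div} provides $u_j,v_j,s_j,w_j\in T\Z[T]$ solving (a).
\end{proof}

We will write each $z_j$ as $y_j+y_j'-2x$. Using three terms, rather than a difference, allows the new variables to be distinct even when $z_j=0$.

\begin{lemma}\label{lemma:recurrence}
Let $d^*(A)>0$, let $(d_i)_{i\in\N}$ be increasing, let $Z_1,\ldots,Z_M\in T\Z[T]$ and let $L\in\N$. There are $d\in\FS(d_i\mid i\in\N)$ with $d>L$, and pairwise distinct elements
\[
x,\quad x+d,\quad y_1,\ldots,y_M,\quad y_1',\ldots,y_M'
\]
of $A$, all greater than $d$, such that $y_j+y_j'-2x=Z_j(d)$ for every $j\le M$.
\end{lemma}
\begin{proof}
Choose integers $K_1,\ldots,K_M$, each sufficiently large in terms of the previous ones and of $Z_1,\ldots,Z_M$, so that the $2M+2$ polynomials
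\[
0,\qquad T,\qquad Z_j+K_jT,\qquad -K_jT\qquad(j\le M)
\]
have pairwise distinct linear coefficients. They then take pairwise distinct values at all sufficiently large integers. After discarding finitely many $d_i$, we may assume that every $d\in\FS(d_i\mid i\in\N)$ is such an integer and exceeds $L$.

Apply Fact~\ref{fact:bm} to these polynomials. Among the infinitely many $x$ that it provides, take one so large that all the resulting elements of $A$ exceed $d$. Put $y_j=x+Z_j(d)+K_jd$ and $y_j'=x-K_jd$.
\end{proof}

Together with Fact~\ref{fact:large}, the first two points below give Theorem~\ref{athm:mrdp}.

\begin{thm}\label{thm:main}
Let $S\subseteq\N^k$ be c.e. There is an integer polynomial $P(a,t,x,y,y')$ of degree four, where $a$ is a $k$-tuple and $y,y'$ are $M$-tuples, with the following properties.
\begin{enumerate}
\item\label{point:sound} If $(a,t,x,y,y')$ is an integer zero of $P$ with $t\ne0$, then $a\in S$.
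\item\label{point:large} If $a\in S$, the set $C$ is large and $L\in\N$, then there is an injective tuple $(t,x,y,y')$ of elements of $C$ greater than $L$ with $P(a,t,x,y,y')=0$.
\item\label{point:dense} If $a\in S$, $d^*(A)>0$ and $L\in\N$, then there is an injective tuple $(x',x,y,y')$ of elements of $A$ greater than $L$ with $P(a,x'-x,x,y,y')=0$.
\end{enumerate}
Moreover, $P$ is a sum of squares of integer polynomials of degree at most two, and it is unchanged when the same number is added to $x$ and to all the $y_j$ and $y_j'$.
\end{thm}
\begin{proof}
With the $G_i$ from Proposition~\ref{pr:origin}, define
\[
P(a,t,x,y,y')=\sum_iG_i\bigl(a,\ t,\ y_1+y_1'-2x,\ \ldots,\ y_M+y_M'-2x\bigr)^2.
\]
The last sentence of the statement is clear, and point~\ref{point:sound} follows from the first part of that proposition.

Let $a\in S$, and let $Z$ be given by the second part of the proposition. If $C$ is large, apply Lemma~\ref{lemma:recurrence} to $A=C$ and to a sequence whose finite sums lie in $C$. Then $t=d$ belongs to $C$, and
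\[
P(a,d,x,y,y')=\sum_iG_i(a,d,Z(d))^2=0.
\]
This proves point~\ref{point:large}. For point~\ref{point:dense}, apply the lemma to $A$ and any increasing sequence, and put $x'=x+d$.
\end{proof}

\begin{rem}\label{rem:inhomogeneous}
The polynomial $P$ is not homogeneous in the witness variables. If it were, clearing denominators would show that $a\in\N^k$ belongs to $S$ exactly when it has positive rational witnesses. The inhomogeneous system~\eqref{eq:div} is what lets us avoid all questions about rational points.
\end{rem}

\section{Degrees of regularity}\label{sec:degrees}

Call a set $S\subseteq\N^k$ \emph{$r$-regular} if every $r$-colouring of $\N$ has a monochromatic tuple in $S$. To apply Theorem~\ref{thm:main}, we need such a tuple inside a large colour.

\begin{lemma}\label{lemma:dilation}
Let $S\subseteq\N^k$ be $r$-regular and satisfy $nS\subseteq S$ for all $n\in\N$. Then every $r$-colouring of $\N$ has a large colour $C$ with $S\cap C^k\ne\emptyset$.
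\end{lemma}
\begin{proof}
By compactness there is $L$ such that every $r$-colouring of $\{1,\ldots,L\}$ has a monochromatic tuple in $S$. Given an $r$-colouring $\chi$ of $\N$, colour each $n$ by the tuple $(\chi(n),\chi(2n),\ldots,\chi(Ln))$. Let $B$ be a large colour of this new colouring, and fix $n\in B$.

Some $a\in S\cap\{1,\ldots,L\}^k$ is monochromatic for the colouring $i\mapsto\chi(in)$. Then $na\in S$ has all its coordinates in one colour $C$ of $\chi$. By the definition of $B$ we have $a_1B\subseteq C$, so $C$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{athm:degree}]
For $e\in\N$ let
\[
S_e=\{(a,2^ja)\mid a,j\in\N,\ j\le|W_e|\}.
\]
The condition $j\le|W_e|$ is c.e.\ in $(e,j)$, so the set $\{(e,a,b)\mid(a,b)\in S_e\}$ is c.e. Let $P$ be the polynomial that Theorem~\ref{thm:main} associates with this set. For fixed $e$, consider the equation
\begin{equation}\label{eq:universal}
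P(e,a,b,t,x,y,y')=0
\end{equation}
in the variables $a,b,t,x,y,y'$.

Suppose that $\rho=|W_e|$ is finite, and colour $n$ by $v_2(n)$ modulo $\rho+1$. Every solution of~\eqref{eq:universal} in $\N$ has $t\ne0$, so it has $b=2^ja$ for some $1\le j\le\rho$. Thus $a$ and $b$ have different colours, and~\eqref{eq:universal} is not $(\rho+1)$-regular.

Now let $r\in\N$ satisfy $r\le|W_e|$. In any $r$-colouring, two of $1,2,4,\ldots,2^r$ have the same colour, so $S_e$ is $r$-regular. By Lemma~\ref{lemma:dilation}, every $r$-colouring has a large colour $C$ containing both coordinates of some $(a,b)\in S_e$. Theorem~\ref{thm:main}.\ref{point:large} extends this pair to a solution of~\eqref{eq:universal} inside $C$. Hence~\eqref{eq:universal} is $r$-regular.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{aco:complexity}]
By compactness, a system is $r$-regular if and only if there is $L$ such that every $r$-colouring of $\{1,\ldots,L\}$ has a monochromatic solution. For given $r$ and $L$ this can be checked by a finite search. Therefore $r$-regularity is $\Sigma^0_1$, uniformly in $r$, and partition regularity is $\Pi^0_2$.

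The set $\{e\mid W_e\text{ is infinite}\}$ is $\Pi^0_2$-complete~\cite[Section~IV.3]{soare}, and Theorem~\ref{athm:degree} reduces it to partition regularity of~\eqref{eq:universal}. As $P$ is a sum of squares, this equation is equivalent to a system of equations of degree at most two in the same variables. This proves the first point.

Likewise, Theorem~\ref{athm:degree} reduces $\{e\mid |W_e|\ge r\}$ to $r$-regularity. This set is $\Sigma^0_1$-complete: to a given computation, associate a machine that enumerates $\N$ if the computation halts and enumerates nothing otherwise. This proves the second point.

An algorithm as in the third point would make partition regularity $\Sigma^0_1$, contradicting the first.
\end{proof}

\begin{rem}\label{rem:conventions}
Some authors require monochromatic solutions to be injective, and others, as in~\cite{dlmrv}, require infinitely many of them. Theorem~\ref{athm:degree} holds with either requirement, because $a\ne b$ and the witnesses can be chosen injective and greater than any given bound. It also holds over $\Z\setminus\{0\}$: Theorem~\ref{thm:main}.\ref{point:sound} covers all integer zeros with $t\ne0$, and the colouring by $v_2$ extends to negative integers. In all these senses partition regularity is $\Pi^0_2$ by compactness, hence $\Pi^0_2$-complete.
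\end{rem}

\begin{rem}
The same complexity occurs for patterns $x_1,\ldots,x_n,f(x_1,\ldots,x_n)$, that is, for equations $z=f(x_1,\ldots,x_n)$. With three new variables $c_0,c_1,c_2$, take
\[
f=c_1+c_2-c_0-(c_1+c_2)\,P(e,a,b,t,x,y,y').
\]
Since $P$ takes nonnegative integer values, $f$ can be positive only if $P=0$. Conversely, by Fact~\ref{fact:bm}, every large set contains a four-term arithmetic progression $c_0,c_1,c_2,z$, and this satisfies $z=c_1+c_2-c_0$. So the proof of Theorem~\ref{athm:degree} applies to $z=f$.
\end{rem}

\begin{rem}
Fix a computably axiomatised theory that interprets arithmetic and proves only true arithmetical sentences. The set of $e$ for which it proves that~\eqref{eq:universal} is PR is c.e., and so is the set of $e$ for which it proves the opposite. As a $\Pi^0_2$-complete set is neither c.e.\ nor the complement of a c.e.\ set, some equation in this family is PR without the theory proving it, and another fails to be PR without the theory proving it.
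\end{rem}

\section{Computable colourings, growth and density}\label{sec:examples}

For the first part of Theorem~\ref{athm:computable} we use a diagonal construction.

\begin{lemma}\label{lemma:matching}
There is a c.e.\ set $S$ of pairs $(a,b)\in\N^2$ with $a<b$ such that no number occurs in two different pairs, and every c.e.\ set of positive upper Banach density contains both coordinates of some pair.
\end{lemma}
\begin{proof}
We enumerate $S$ in stages, visiting each $e\in\N$ infinitely often. Suppose that at stage $s$ we visit an index $e$ that has not yet been \emph{served}. Among the elements of $W_e$ enumerated within $s$ steps, look for $a,b$ such that $b-a>e$ and both are at distance more than $e$ from every number used so far. If there are such elements, put the least such pair in $S$, declare $e$ served, and call $a,b$ \emph{used, with label $e$}. The resulting set $S$ is c.e., and its pairs are disjoint.

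Let $U$ be the set of all numbers ever used. For each $e$, any two elements of $U$ with labels at least $e$ are more than $e$ apart, and fewer than $2e$ elements have a smaller label. Hence $d^*(U)\le1/e$ for all $e$, that is, $d^*(U)=0$.

Suppose that $d^*(W_e)>0$. The numbers within distance $e$ of $U$ form a set of upper Banach density zero, so $W_e$ has infinitely many elements outside it. Choose two of these that are more than $e$ apart. Once both have been enumerated, they are available at every visit to $e$. Therefore $e$ is served at some stage, and the pair chosen then lies in $W_e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{athm:computable}]
In both parts we choose a c.e.\ set $S\subseteq\N^2$, take $P$ from Theorem~\ref{thm:main}, and consider the equation $P(a,b,t,x,y,y')=0$ in all its variables. Every solution in $\N$ has $(a,b)\in S$, and every pair in $S$ that lies in a large set extends to a solution in that set.

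For the first part, take $S$ from Lemma~\ref{lemma:matching}. Colour the second coordinates of its pairs red and all other numbers blue. As the pairs are disjoint, none is monochromatic, so the equation is not $2$-regular. On the other hand, a computable finite colouring has a large colour $C$ by Fact~\ref{fact:large}. This colour is c.e.\ and has positive upper Banach density. It therefore contains a pair from $S$, and hence a solution.

For the second part we may assume that $g$ is nondecreasing. Take
\[
S=\{(a,2^ja)\mid a,j\in\N,\ a\ge g(j)\}.
\]
This set is closed under dilation by positive integers. It is $r$-regular for every $r$, as two of the numbers $2^ig(r)$ with $0\le i\le r$ have the same colour. By Lemma~\ref{lemma:dilation} the equation is PR. Now colour $n$ by $v_2(n)$ modulo $r$. A monochromatic solution has $b=2^ja$ with $j$ a positive multiple of $r$, so $a\ge g(j)\ge g(r)$.
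\end{proof}

We turn to Theorem~\ref{athm:density}. For $D\subseteq\N$, call a set \emph{$D$-free} if no two of its elements differ by an element of $D$. The following is a theorem of K\v r\'\i\v z~\cite{kriz}.

\begin{fact}\label{fact:kriz}
For every $\delta<1/2$ there is $D\subseteq\N$ such that some $D$-free set has upper Banach density greater than $\delta$, but $\N$ is not a finite union of $D$-free sets.
\end{fact}

We need an enumerable example. It comes from gluing finite examples together, as is usual in proofs of K\v r\'\i\v z's Theorem. We give the details in order to check that the procedure is effective.

\begin{lemma}\label{lemma:kriz}
There is a c.e.\ set $D\subseteq\N$ with the following properties.
\begin{enumerate}
\item Some $D$-free subset of $\N$ has positive upper density.
\item For every $r$ there is $L$ such that no interval of length $L$ is a union of $r$ $D$-free sets.
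\end{enumerate}
\end{lemma}
\begin{proof}
We claim that for each $i\in\N$ there are $m_i\ge2$, a finite nonempty $D_i\subseteq\N$, and disjoint $D_i$-free sets of integers $A_i^0,A_i^1\subseteq[0,m_i-\max D_i)$ such that
\begin{itemize}
\item $0\in A_i^0$ and $|A_i^0|=|A_i^1|\ge\delta_im_i$, where $\delta_i=(1-2^{-i-1})/2$;
\item $\{0,\ldots,m_i-1\}$ is not a union of $i$ $D_i$-free sets.
\end{itemize}
Apply Fact~\ref{fact:kriz} to $\delta_i$, obtaining a set $D'$ and a $D'$-free set $A'$ with $d^*(A')>\delta_i$. By compactness there is a finite nonempty $D_i\subseteq D'$ such that no sufficiently long interval is a union of $i$ $D_i$-free sets. Let $s=\max D_i$, and choose a sufficiently long interval $I$ with $|A'\cap I|\ge\delta_i(|I|+2s)$. Put $m_i=|I|+2s$, let $A_i^0$ be the translate of $A'\cap I$ with minimum $0$, and put $A_i^1=A_i^0+s$. These two sets are disjoint because $s\in D_i$, and the claim follows.

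The conditions in the claim are decidable properties of finite data. We may therefore compute such data from $i$ by exhaustive search. Let $M_i=m_1\cdots m_{i-1}$ and
\[
D=\bigcup_{i\in\N}M_iD_i.
\]
This set is c.e. The second point holds with $L=M_{r+1}$, since every interval of this length contains a progression $n+M_r\cdot\{0,\ldots,m_r-1\}$.

For the first point, write each integer $n\ge0$ as $\sum_in_iM_i$ with $0\le n_i<m_i$. Let $A$ consist of those $n$ such that $n_i\in A_i^0\cup A_i^1$ for all $i$, and the number of $i$ with $n_i\in A_i^1$ is even. This number is finite because $0\in A_i^0$. For every $k\in\N$,
\[
\frac{|A\cap[0,M_{k+1})|}{M_{k+1}}=\frac12\prod_{i\le k}\frac{2|A_i^0|}{m_i}\ge\frac12\prod_{i\le k}(1-2^{-i-1})\ge\frac14.
\]
Suppose that $n$ and $n+M_id$ both belong to $A$, where $d\in D_i$. Since $n_i+d<m_i$, they differ only in the $i$-th digit. By the parity condition, $n_i$ and $n_i+d$ lie both in $A_i^0$ or both in $A_i^1$, which is impossible. So $A\setminus\{0\}$ is as required.
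\end{proof}

\begin{proof}[Proof of Theorem~\ref{athm:density}]
Apply Theorem~\ref{thm:main}, with $k=1$, to the set $D$ from Lemma~\ref{lemma:kriz}. The equation
\begin{equation}\label{eq:invariant}
P(b-a,\ x'-x,\ x,\ y,\ y')=0
\end{equation}
is unchanged when the same number is added to all its variables. An injective solution has $x'-x\ne0$, hence $b-a\in D$. So a $D$-free set contains no injective solution, and there is such a set of positive upper density.

Now consider an $r$-colouring of $\N$. The union of the colours of upper density zero has upper density zero, so its complement contains arbitrarily long intervals. By Lemma~\ref{lemma:kriz}, some colour $C$ of positive upper density contains elements $a,b$ with $b-a\in D$. Theorem~\ref{thm:main}.\ref{point:dense}, with $L=b$, extends them to an injective solution of~\eqref{eq:invariant} inside $C$.
\end{proof}

\section{Open problems}

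Our equations have degree four and many variables. A Rado-type theorem remains possible for smaller classes, including those studied in~\cite{dlmrv}.

\begin{question}\
\begin{enumerate}
\item Is partition regularity decidable for equations $z=f(x,y)$ with $f$ a polynomial? Is it decidable for all polynomial equations in three variables?
\item Is it decidable for a single equation of degree two, or of degree three?
\end{enumerate}
\end{question}

As explained in Remark~\ref{rem:inhomogeneous}, our method does not produce homogeneous equations.

\begin{question}
Is there a homogeneous polynomial equation that is not PR over $\N$, but has monochromatic solutions in every computable finite colouring?
\end{question}

Lemma~\ref{lemma:curves} is an identity valid over any commutative ring, whereas the descent in Lemma~\ref{lemma:descent} uses that $\Z$ is discrete in $\mathbb R$.

\begin{problem}
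Find an analogue of Proposition~\ref{pr:div} for the ring of integers of an arbitrary number field.
\end{problem}

\end{document}
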